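\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Der}{\mathsf{Der}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\id}{id}
\setlist[enumerate]{label=(\arabic*)}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

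\title{\textbf{Free Stein Dimension, Amenability, and $L^2$-Rigidity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the free Stein dimension and the non-microstates free entropy dimensions of every generating tuple of an amenable tracial von Neumann algebra. In particular, we prove a conjecture of Charlesworth and Nelson on the hyperfinite $\II_1$ factor. We show that a real closable derivation into the coarse bimodule is approximately inner exactly when its semigroup converges uniformly off the amenable summand, and that a diffuse regular amenable subalgebra forces this to happen. Thus free Stein dimension greater than one rules out both $L^2$-rigidity and Cartan subalgebras, with no further hypothesis on the generators. Finally, we compute the upper and lower free Stein dimensions of all finitely generated tracial von Neumann algebras.
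\end{abstract}

\maketitle

\section*{Introduction}

Let $(M,\tau)$ be a tracial von Neumann algebra generated by self-adjoint elements $X=(x_1,\ldots,x_n)$, and let $A=\C\<X\>$. The \emph{free Stein dimension} $\sigma(A,\tau)$ of Charlesworth and Nelson \cite{CN21,CN22} measures the space of derivations from $A$ to the coarse bimodule that have a conjugate variable. Inner derivations give a lower bound for it, and the non-microstates free entropy dimensions give upper bounds:
\begin{equation}\label{eqn:chain}\tag{$*$}
1-\beta_0(M,\tau)\leq \sigma(A,\tau)\leq \delta^*(X)\leq \delta^\star(X)
\end{equation}
(see \cite[Corollary 4.4]{CN21} and \cite[Lemma 4.1]{CS05}). Here $\beta_0(M,\tau):=\sum_i \alpha_i^2/n_i^2$, where the sum runs over the direct summands $M_{n_i}(\C)$ of $M$ and $\alpha_i$ is the trace of the unit of the $i$th summand.

This paper asks which properties of $M$ force equality in the first bound. Two answers were given in \cite{CN22}: equality holds if $M$ is abelian, and it holds if $M$ is an $L^2$-rigid $\II_1$ factor and $A$ contains a non-amenability set. The second result rests on a theorem of Dabrowski and Ioana \cite{DI16}. Charlesworth and Nelson conjectured equality for the hyperfinite $\II_1$ factor, and asked whether the non-amenability set is needed. Since then, Garcia Guinto \cite{GG25} has proved a Schreier formula for $\sigma$, and Kumar and Wirth \cite{KW26} have extended $L^2$-rigidity to the non-tracial setting. The recently announced isomorphism of the free group factors \cite{OAI26a} (see also \cite{Shl26}) implies that $\sigma(A,\tau)$ can depend on the choice of $A$.

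Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:coarse} contains the estimate on which the paper rests. In Section~\ref{sec:amenable} we prove that
\[
\sigma(A,\tau)=\delta^*(X)=\delta^\star(X)=1-\beta_0(M,\tau)
\]
for every generating tuple of every \emph{amenable} $M$ (see Theorem~\ref{thm:amenable}). This contains both the abelian theorem and the conjecture. It is also the non-microstates counterpart of Jung's theorem \cite{Jun03} that $\delta_0(X)$ has this value. It follows that $n\geq 2$ variables with finite free entropy $\chi^*$ generate a non-amenable algebra, which Dabrowski \cite{Dab10} had shown under the stronger hypothesis of finite free Fisher information.

In Section~\ref{sec:rigidity} we characterize approximately inner derivations by the uniform convergence of their semigroups (see Theorem~\ref{thm:characterization}). This removes the non-amenability set from the second result of \cite{CN22} (see Corollary~\ref{cor:rigid}).

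In Section~\ref{sec:regular} we show that $\sigma(A,\tau)=1$ whenever $M$ has a diffuse regular amenable subalgebra (see Theorem~\ref{thm:regular}). The proof applies to arbitrary real closable derivations into multiples of the coarse bimodule. It therefore confirms the conjecture on absence of Cartan subalgebras made in \cite[Section 1.2]{DI16}, where algebraic derivations and Lipschitz conjugate variables were treated. It also shows that $L(\Gamma)$ has no Cartan subalgebra if $\beta_1^{(2)}(\Gamma)>0$ (see Corollary~\ref{cor:cartan}). For this question see \cite[Problem V]{Ioa18}, and for earlier results assuming weak amenability or the complete metric approximation property see \cite{OP10b,PV14}.

Lastly, in Section~\ref{sec:upper_lower} we prove that for \emph{any} finitely generated $M$, equality holds in the first bound of \eqref{eqn:chain} once $A$ is large enough (see Theorem~\ref{thm:eventually}). Hence the von Neumann algebra invariants introduced in \cite[Section 6]{CN22} are given by
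\[
\overline{\sigma}(M,\tau)=\underline{\sigma}(M,\tau)=1-\beta_0(M,\tau).
\]
None of the proofs depend on \cite{OAI26a,Shl26}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
Unless stated otherwise, $(M,\tau)$ has separable predual. We write $\M:=M\bar\otimes M^\circ$, and $\Aff(\M)$ for the algebra of affiliated operators with the measure topology. The algebraic tensor product is denoted $\odot$, and the operator norm unit ball of an algebra $P$ is denoted $(P)_1$. A subalgebra $Q\subset M$ is \emph{regular} if its normalizer $\mathcal N_M(Q)$ generates $M$.

The letter $z$ is reserved for the largest central projection such that $Mz$ is amenable. We use two forms of the equivalence of amenability and semidiscreteness (see \cite{Con76,BO08}):
\begin{itemize}
\item[(A1)] If $Q$ is amenable, then every Hilbert $P$-$Q$ bimodule is a representation of $P\otimes_{\min}Q^\circ$.
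\item[(A2)] If $c\in M_+$ is central and $a\otimes b^\circ\mapsto\tau(cab)$ is bounded for the minimal norm, then $c=cz$.
\end{itemize}

\subsection{Bimodules}
A Hilbert $M$-bimodule is a representation of $M\otimes_{\max}M^\circ$ via $(a\otimes b^\circ)\xi=a\xi b$. We call it \emph{coarse} if it embeds in a multiple of $L^2(\M)$. Every bimodule has a largest coarse sub-bimodule, and we call the orthogonal complement its \emph{singular} part. A vector $\xi$ is \emph{subtracial} if $\|x\xi\|,\|\xi x\|\leq\|x\|_2$ for all $x\in M$, and \emph{tracial} if equality always holds. Vectors $\xi_k$ in bimodules $\H_k$ are \emph{asymptotically central} if $\|[x,\xi_k]\|\to0$ for all $x\in M$.

If the $\xi_k$ are subtracial and asymptotically central, then any limit point of their vector functionals has the form $a\otimes b^\circ\mapsto \tau(cab)$ with $0\leq c\leq 1$ central. So by (A2),
\begin{equation}\label{eqn:gap}
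\|(1-z)\xi_k\|\to0\quad\text{if in addition every $\H_k$ is coarse.}
\end{equation}
Recall also that the projection of $\xi$ onto the $P$-central vectors lies in the closed convex hull of $\{u\xi u^*\colon u\in\mathcal U(P)\}$.

A normal unital completely positive map $\Phi\colon M\to M$ that is symmetric on $L^2(M)$ determines a bimodule with a cyclic tracial vector $\Omega$ satisfying $\<a\Omega b,\Omega\>=\tau(a\Phi(b))$. We call $\Omega$ \emph{the vector of} $\Phi$. One has
\begin{equation}\label{eqn:vector}
\<[x,\Omega],y\Omega\>=\<x-\Phi(x),y\>,\qquad \|[x,\Omega]\|^2=2\<x-\Phi(x),x\>.
\end{equation}

\subsection{Derivations and Free Stein Dimension}
Given a tuple $X=(x_1,\ldots,x_n)$ of self-adjoint elements, let $D_X$ be the column with entries $x_j\otimes1-1\otimes x_j^\circ$, so that $D_X\xi=([x_j,\xi])_j$. Let $e_X\in\M$ and $K_X\in M_n(\M)$ be the kernel projections of $D_X$ and $D_X^*$. If $X$ generates $M$, then $e_X$ projects onto the Hilbert--Schmidt operators commuting with $M$. These are supported on the matrix summands, and $(\tau\otimes\tau^\circ)(e_X)=\beta_0(M,\tau)$ (compare the proof of \cite[Theorem 2.1]{CN22}). Thus, for the non-normalized trace on $M_n(\M)$,
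\begin{equation}\label{eqn:trace}
\Tr(K_X)=n-1+\beta_0(M,\tau).
\end{equation}

Let $A\subset M$ be a unital $*$-subalgebra. A derivation on $A$ is \emph{approximately inner} if it is a pointwise limit of a net of inner derivations. For $\delta\colon A\to L^2(\M)$ this means that $K_X\delta(X)=0$ for all tuples $X$ of self-adjoint elements of $A$. For derivations into direct sums it can be checked coordinatewise.

\begin{lem}\label{lem:affiliated}
A derivation $\delta\colon A\to L^2(\M)$ is approximately inner if and only if $\delta=[\cdot,\xi]$ for some $\xi\in\Aff(\M)$. If $A=\C\<X\>$, one can take $\xi=D_X^{-1}\delta(X)$, where the row $D_X^{-1}$ is the partial inverse of $D_X$ over $\Aff(\M)$.
\end{lem}
\begin{proof}
If $\delta=[\cdot,\xi]$, multiply on the right by $1_{[0,m]}(|\xi|)$ and let $m\to\infty$. Conversely, if $K_X\delta(X)=0$ then $\xi_X:=D_X^{-1}\delta(X)$ satisfies $D_X\xi_X=\delta(X)$ and $e_X\xi_X=0$. For $X\subset X'$ this gives $\xi_{X'}-\xi_X=(e_X-e_{X'})\xi_{X'}$. The projections $e_X$ decrease, so the net $(\xi_X)$ is Cauchy in measure, and its limit implements $\delta$.
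\end{proof}

Now suppose $A$ is weakly dense. As in \cite{CN22}, $\Der_{1\otimes1}(A,\tau)$ consists of the derivations $\delta\colon A\to L^2(\M)$ with $1\otimes1\in\dom(\delta^*)$. These satisfy $A\odot A^\circ\subset\dom(\delta^*)$ and so are closable. If $A=\C\<X\>$, the derivations $A\to L^2(\M)$ form a Hilbert space with norm $\|\delta\|_X:=\|\delta(X)\|$, and $\sigma(A,\tau)$ is the dimension of the closure of $\Der_{1\otimes1}(A,\tau)$ as a right $\M$-module. This closure contains the approximately inner derivations, which have dimension $n-\Tr(K_X)$. Hence
\begin{equation}\label{eqn:criterion}
\sigma(A,\tau)=1-\beta_0(M,\tau)\iff\text{every $\delta\in\Der_{1\otimes1}(A,\tau)$ is approximately inner.}
\end{equation}

Let $J$ be the conjugate-linear $*$-automorphism of $\M$ with $J(a\otimes b^\circ)=b^*\otimes(a^*)^\circ$, and put $\delta^\dagger(x):=J\delta(x^*)$. The space $\Der_{1\otimes1}(A,\tau)$ is closed under taking $\operatorname{Re}\delta=\frac12(\delta+\delta^\dagger)$ and $\operatorname{Im}\delta=\frac1{2i}(\delta-\delta^\dagger)$, so it suffices to test \eqref{eqn:criterion} when $\delta=\delta^\dagger$.

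More generally, a derivation into a Hilbert bimodule is \emph{real} if $\<x\delta(y),\delta(w)\>=\<\delta(w^*),\delta(y^*)x^*\>$ for all $x,y,w\in A$. If $\delta$ is real and closable, then $\A:=M\cap\dom(\bar\delta)$ is a $*$-algebra on which $\bar\delta$ is a derivation. Moreover, with $\Delta:=\delta^*\bar\delta$, the operators
\[
e^{-t\Delta}\qquad\text{and}\qquad\rho_t:=(1+t\Delta)^{-1}\qquad(t>0)
\]
restrict to normal unital completely positive maps on $M$ \cite{DL92,Sau90}. We usually write $\delta$ for $\bar\delta$. By the spectral theorem,
\[
\|\delta\rho_t(x)\|\leq\tfrac12t^{-1/2}\|x\|_2,\qquad \|x-\rho_t(x)\|_2^2\leq\<x-\rho_t(x),x\>\leq t\|\delta(x)\|^2.
\]
We say $\delta$ is \emph{rigid on} a subalgebra $P$ if $\sup_{x\in(P)_1}\|x-\rho_t(x)\|_2\to0$ as $t\to0$. Using $e^{-t\Delta}$ in place of $\rho_t$ gives the same condition. Following \cite{Pet09} and \cite[Definition 4.1]{DI16}, $M$ is \emph{$L^2$-rigid} if every densely defined real closable derivation into a coarse bimodule is rigid on $M$.

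\section{Asymptotically Coarse Vectors}\label{sec:coarse}

The projection $K_X$ acts on coarse bimodules, but not on general ones. We will approximate it by the contractions
\[
R_\lambda:=\lambda(\lambda+D_XD_X^*)^{-1}\in M_n(M\otimes_{\max}M^\circ),\qquad\lambda>0,
\]
which satisfy $\|R_\lambda-K_X\|_2\to0$ as $\lambda\to0$. Here and below, $\|T\|_2$ refers to the image of $T$ in $\M$ or $M_n(\M)$.

\begin{defi}
A bounded sequence of vectors $v_k$ in $M$-bimodules $\H_k$ is \textbf{asymptotically coarse} if $\|T_kv_k\|\to0$ for every bounded sequence $T_k\in M\otimes_{\max}M^\circ$ with $\|T_k\|_2\to0$.
\end{defi}

It suffices to test $T_k\in M\odot M^\circ$. The property holds for null sequences, and it is preserved by taking sums, passing to subsequences, and applying a fixed element of $M\odot M^\circ$.

\begin{lem}\label{lem:resolvent}
Suppose each coordinate of $v_k\in\H_k^n$ is asymptotically coarse, and let $P_k$ be the projection of $\H_k^n$ onto $(D_X\H_k)^\perp$. Then
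\[
\lim_{\lambda\to0}\limsup_{k\to\infty}\|(R_\lambda-P_k)v_k\|=0.
\]
\end{lem}
\begin{proof}
For fixed $k$ we have $R_\mu\to P_k$ strongly as $\mu\to0$. If the conclusion failed, then along a subsequence we could choose $0<\mu_k<\lambda_k\to0$ with $\|(R_{\lambda_k}-R_{\mu_k})v_k\|$ bounded away from zero. This is impossible because $\|R_{\lambda_k}-R_{\mu_k}\|_2\to0$.
\end{proof}

\begin{prop}\label{prop:key}
Let $\tilde M\supset M$ be a tracial von Neumann algebra containing a standard semicircular element $s$ free from $M$. Let $\Omega_k$ be tracial vectors in $\tilde M$-bimodules $\H_k$, and suppose they are asymptotically central for $M$. Then $(s\Omega_k')$ is asymptotically coarse over $M$ for each of the following choices:
\begin{enumerate}
\item $\Omega_k'=\Omega_kz$;
\item $\Omega_k'$ is the projection of $\Omega_k(1-z)$ onto the $M$-central vectors;
\item $\Omega_k'$ is the singular component of $\Omega_k$ in the $Q$-bimodule $\H_k$, where $Q\subset M$ is a regular amenable von Neumann subalgebra.
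\end{enumerate}
In case (3), the coarse and singular parts of $\H_k$ over $Q$ are $M$-sub-bimodules.
\end{prop}
\begin{proof}
We may assume $\tilde M=W^*(M,s)$. Represent this algebra on $\bigoplus_{m\geq1}L^2(M)^{\otimes m}$, with $M$ acting on the first factor and $s=\ell+\ell^*$, where $\ell\xi=1\otimes\xi$ (see \cite{Shl99}). Then $\ell^*a\ell=\tau(a)$ for $a\in M$. Identify $\ell$ and $s$ with $\ell\otimes1$ and $s\otimes1$. For $T\in M\otimes_{\min}M^\circ$ we obtain
\begin{equation}\label{eqn:creation}
\ell^*T\ell=E(T):=1\otimes(\tau\otimes\id)(T),\qquad\|T\ell\|_{\min}^2=\|E(T^*T)\|.
\end{equation}

\noindent\textbf{(1):} Let $T_k\in M\odot M^\circ$ satisfy $\|T_k\|_{\max}\leq1$ and $\|T_k\|_2\to0$, and fix $\eta>0$. Decompose $z=z_0+e_1+\cdots+e_m$ into orthogonal projections, with $z_0$ central, $Mz_0$ finite dimensional, and $\tau(e_i)\leq\eta$. The projection $p:=\sum_ie_i\otimes e_i^\circ$ satisfies $\|\ell^*p\|^2=\|E(p)\|\leq\eta$. So in the minimal tensor product,
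\[
|T_ksp|^2\leq2|T_k\ell p|^2+2|T_k\ell^*p|^2\leq2pE(T_k^*T_k)p+2\eta p.
\]
The two outer expressions belong to $\tilde M\otimes_{\min}(Mz)^\circ$. By (A1), the inequality between them holds on $\H_kz$. Asymptotic centrality gives $\|p\Omega_k-\Omega_k(z-z_0)\|\to0$, and traciality gives $\|E(T_k^*T_k)^{1/2}\Omega_k(z-z_0)\|\leq\|T_k\|_2$. Therefore
\[
\limsup_k\|T_k(s\Omega_k(z-z_0))\|^2\leq2\eta.
\]
For the remaining piece, write $T_k(1\otimes z_0^\circ)=\sum_ra_{k,r}\otimes b_r^\circ$ using an orthonormal basis $(b_r)$ of $Mz_0$. Then $\|a_{k,r}\|_2\leq\|T_k\|_2$, and
\[
\|T_k(s\Omega_kz_0)\|\leq\sum_r\|a_{k,r}s\|_2\|b_r\|\to0.
\]
Since $\eta$ was arbitrary, this proves (1).

In the other two cases we will show that $\Omega'_k$ is subtracial for $M$ and that
\begin{equation}\label{eqn:orthogonal}
\<y_a\xi,\xi\>=0\qquad\text{for all }\xi\in\Omega_k'M,\ a\in (M)_1,\quad\text{where }y_a:=sas-\tau(a).
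\end{equation}
This is enough, since polarization then gives $\|T(s\Omega_k')\|^2=\<E(T^*T)\Omega_k',\Omega_k'\>\leq\|T\|_2^2$ for $T\in M\odot M^\circ$. As $y_a=\ell a\ell+\ell a\ell^*+\ell^*a\ell^*$, equation \eqref{eqn:creation} yields
\begin{equation}\label{eqn:compression}
\|qy_aq^*\|_{\min}\leq3\|E(q^*q)\|^{1/2}\qquad\text{for }q\in(M\otimes_{\min}M^\circ)_1.
\end{equation}

\noindent\textbf{(2):} The vector $\Omega_k'$ is subtracial, being a limit of convex combinations of the vectors $u\Omega_k(1-z)u^*$. Since $M(1-z)$ is diffuse, we can split $1-z$ into projections $e_1,\ldots,e_m$ of trace at most $1/m$. For $\xi=\Omega_k'b=b\Omega_k'$ with $b\in(M)_1$, centrality and \eqref{eqn:compression} give
\[
|\<y_a\xi,\xi\>|=\Big|\Big\langle\sum_ie_ib^*y_abe_i\,\Omega_k',\Omega_k'\Big\rangle\Big|\leq\max_i\|e_ib^*y_abe_i\|\leq3m^{-1/2}.
\]
Letting $m\to\infty$ proves \eqref{eqn:orthogonal}.

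\noindent\textbf{(3):} Left or right multiplication by $g\in\mathcal N_M(Q)$ twists the action of $Q\odot Q^\circ$ by an automorphism that extends to $Q\bar\otimes Q^\circ$. It therefore preserves the coarse part and the singular part $\H_k^s$. By regularity both are $M$-bimodules. In particular, $\Omega_k'$ is subtracial for $M$ and $\Omega_k'M\subset\H_k^s$.

By (A1), $\tilde M\otimes_{\min}Q^\circ$ acts on $\H_k$. The representations of $Q\otimes_{\min}Q^\circ$ on $\H_k^s$ and on $L^2(Q\bar\otimes Q^\circ)$ are disjoint. So the Kaplansky density theorem provides a net of self-adjoint contractions $p_\alpha\in Q\otimes_{\min}Q^\circ$ with $p_\alpha\to1$ strongly on $\H_k^s$ and $\|p_\alpha\|_2\to0$. Fix $\eta>0$. The projections $f_\alpha:=1_{[0,\eta]}(E(p_\alpha^2))\in1\otimes Q^\circ$ have traces tending to one, so they converge strongly to $1$ on $\H_k$. Put $q_\alpha:=p_\alpha f_\alpha$. Then $E(q_\alpha^*q_\alpha)\leq\eta$, and $q_\alpha^*\xi\to\xi$ for $\xi\in\H_k^s$. Now \eqref{eqn:compression} gives $|\<y_a\xi,\xi\>|\leq3\sqrt\eta\,\|\xi\|^2$, and \eqref{eqn:orthogonal} follows.
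\end{proof}

\section{Amenable von Neumann Algebras}\label{sec:amenable}

Let $S=(s_1,\ldots,s_n)$ be a standard free semicircular family, free from $X$. In terms of the free Fisher information $\Phi^*$, the largest quantity in \eqref{eqn:chain} is defined by $\delta^\star(X)=n-\liminf_{\epsilon\to0}\epsilon^2\Phi^*(X+\epsilon S)$. If $E_\epsilon$ is the conditional expectation onto $W^*(X+\epsilon S)$, then \cite[Corollary 3.9]{Voi98a} gives
\[
\epsilon^2\Phi^*(X+\epsilon S)=\|E_\epsilon S\|_2^2:=\sum_j\|E_\epsilon s_j\|_2^2.
\]
We will show that the component of $S$ selected by $K_X$ can be asymptotically recovered from $X+\epsilon S$.

\begin{thm}\label{thm:amenable}
Let $(M,\tau)$ be either an amenable tracial von Neumann algebra or a $\II_1$ factor with property (T). For any finite tuple $X$ of self-adjoint generators of $M$, one has
\[
\sigma(\C\<X\>,\tau)=\delta^*(X)=\delta^\star(X)=1-\beta_0(M,\tau).
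\]
\end{thm}
\begin{proof}
Fix $\epsilon_k\to0$ and write $E_k:=E_{\epsilon_k}$. By \eqref{eqn:chain} and \eqref{eqn:trace}, it suffices to prove $\liminf_k\|E_kS\|_2^2\geq\Tr(K_X)$.

Let $\Omega_k$ be the vector of $E_k$, viewed as a map on $\tilde M:=W^*(M,S)$. It commutes with $X+\epsilon_kS$, so
\[
v_k:=([s_j,\Omega_k])_{j=1}^n=-\epsilon_k^{-1}D_X\Omega_k.
\]
Since $v_k$ is bounded, $\|[x_j,\Omega_k]\|\to0$ for each $j$. By traciality, $(\Omega_k)$ is asymptotically central for all of $M$.

Each sequence $(s_j\Omega_k)$ is asymptotically coarse. If $M$ is amenable, this is Proposition~\ref{prop:key}.(1). If $M$ has property (T), then $z=0$ and the distance from $\Omega_k$ to the central vectors tends to zero \cite[Proposition 1]{CJ85}, so Proposition~\ref{prop:key}.(2) applies. Exchanging left and right shows that $(\Omega_ks_j)$ is asymptotically coarse as well. As $v_k$ is in the range of $D_X$, Lemma~\ref{lem:resolvent} yields
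\begin{equation}\label{eqn:recover}
\lim_{\lambda\to0}\limsup_k\|R_\lambda v_k\|=0.
\end{equation}

Put $(a\otimes b^\circ)\#s_j:=as_jb$, and $T\#S:=(\sum_jT_{ij}\#s_j)_i$ for $T\in M_n(M\odot M^\circ)$. By freeness, $T\mapsto T\#S$ extends to an isometry from $L^2(M_n(\M),\Tr)$ into $L^2(\tilde M)^n$. Asymptotic centrality gives $\|Tv_k-[T\#S,\Omega_k]\|\to0$ for $T\in M_n(M\odot M^\circ)$. So by \eqref{eqn:vector},
\[
\|Tv_k\|-\sqrt2\,\|(1-E_k)(T\#S)\|_2\to0.
\]
By norm approximation this also holds for $T=R_\lambda$. Combining \eqref{eqn:recover} with $\|R_\lambda-K_X\|_2\to0$, we obtain $\|(1-E_k)(K_X\#S)\|_2\to0$. Consequently
\[
\Tr(K_X)=\<S,K_X\#S\>=\lim_k\<E_kS,K_X\#S\>\leq\Tr(K_X)^{1/2}\liminf_k\|E_kS\|_2.\qedhere
\]
\end{proof}

\begin{cor}
If $n\geq2$ and $\chi^*(x_1,\ldots,x_n)>-\infty$, then $W^*(x_1,\ldots,x_n)$ is neither amenable nor a $\II_1$ factor with property (T).
\end{cor}
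\begin{proof}
Otherwise $\liminf_{t\to0}t\Phi^*(X+\sqrt tS)\geq n-1>0$. Then $\frac12\int_0^\infty\big(\frac n{1+t}-\Phi^*(X+\sqrt tS)\big)\,dt=-\infty$, and this integral is $\chi^*(X)$ up to an additive constant.
\end{proof}

\section{$L^2$-Rigidity}\label{sec:rigidity}

In this section and the next, $A\subset M$ is a weakly dense unital $*$-subalgebra, not necessarily finitely generated, and $\delta$ is a real closable derivation from $A$ to a coarse bimodule. The graph of $\delta$ is separable, so we can write $\delta=(\delta_i)_{i\in\N}\colon A\to L^2(\M)^{\oplus\N}$. Replacing $\delta$ by $\operatorname{Re}\delta\oplus\operatorname{Im}\delta$ affects neither $\Delta$ nor approximate innerness, so we assume $\delta_i=\delta_i^\dagger$ for all $i$.

We first construct a deformation that moves $x\in A$ in the direction $\sum_i\delta_i(x)\#s_i$. This idea comes from the free stochastic dilations of Shlyakhtenko and Dabrowski (see \cite{Shl09} and \cite[Section 3]{DI16}). We need only a weak form of it, which a resolvent provides.

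\begin{lem}\label{lem:deformation}
Let $\tilde M:=M*W^*(s_i\colon i\in\N)$ for a standard free semicircular family $(s_i)$. There are tracial vectors $\Omega_k$ in $\tilde M$-bimodules, asymptotically central for $M$, with the following properties.
\begin{enumerate}
\item Let $P\subset M$ be a von Neumann subalgebra and $e\in M$ a central projection. If $\delta$ is rigid on $Pe$, then the distance from $\Omega_ke$ to the $P$-central vectors tends to zero.
\item If $(s_i\Omega_k)_k$ is asymptotically coarse for every $i$, then $\delta$ is approximately inner.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra $\tilde A$ generated by $A$ and $B:=\C\<s_i\colon i\in\N\>$ is their algebraic free product. Define derivations $\tilde\delta,\partial\colon\tilde A\to L^2(\tilde M\bar\otimes\tilde M^\circ)^{\oplus\N}$ by
\[
\tilde\delta|_A=\delta,\qquad\tilde\delta|_B=0,\qquad\partial|_A=0,\qquad\partial_i(s_j)=1_{i=j}\,1\otimes1.
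\]
The free gradient $\partial$ is closable, and $\partial^*\partial(as_ib)=as_ib$ for $a,b\in A$ \cite{Voi98a}. To see that $\tilde\delta$ is closable, let $v$ and $v'$ be alternating words in centered elements of $A$ and $B$, where $v$ is empty or ends in $B$, and $v'$ is empty or begins in $B$. For $\zeta\in\dom(\delta^*)$ we have $\delta^*\zeta\perp1$. Freeness then gives
\[
\<\tilde\delta(y),v\zeta v'\>=\<y,v(\delta^*\zeta)v'\>
\]
for every alternating centered word $y$, and hence for all $y\in\tilde A$. The vectors $v\zeta v'$ have dense span, so $\tilde\delta^*$ is densely defined.

For $\epsilon>0$, the derivation $\gamma_\epsilon:=(\epsilon\tilde\delta+\partial)\oplus\partial$ is real. It is closable because it is obtained from $\tilde\delta\oplus\partial$ by applying an invertible scalar matrix. Put $\Phi_\epsilon:=(1+\gamma_\epsilon^*\bar\gamma_\epsilon)^{-1}$, fix $\epsilon_k\to0$, and let $\Omega_k$ be the vector of $\Phi_{\epsilon_k}$. By \eqref{eqn:vector},
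\begin{equation}\label{eqn:speed}
\|[x,\Omega_k]\|\leq\sqrt2\,\epsilon_k\|\delta(x)\|\qquad(x\in\A).
\end{equation}
Thus for $x\in(M)_1$ and $t>0$ we have $\|[x,\Omega_k]\|\leq2\|x-\rho_t(x)\|_2+\epsilon_kt^{-1/2}$. This proves asymptotic centrality. Under the hypothesis of (1), it also shows that
\[
\|[u,\Omega_ke]\|\leq\|[ue,\Omega_k]\|+\|[e,\Omega_k]\|\to0
\]
uniformly in $u\in\mathcal U(P)$. This proves (1).

For (2), fix $x\in A$ and set $w_\epsilon:=\epsilon^{-1}(x-\Phi_\epsilon(x))$. The resolvent equation reads
\[
\<w_\epsilon,y\>+\<\gamma_\epsilon w_\epsilon,\gamma_\epsilon y\>=\<\delta(x)\oplus0,\gamma_\epsilon y\>\qquad(y\in\dom\bar\gamma_\epsilon).
\]
Taking $y=w_\epsilon$ bounds $\|w_\epsilon\|_2$ and $\|\gamma_\epsilon w_\epsilon\|$ by $\|\delta(x)\|$. Hence $\tilde\delta(\epsilon w_\epsilon)$ is bounded while $\epsilon w_\epsilon\to0$, and closability forces $\tilde\delta(\epsilon w_\epsilon)\to0$ weakly. Next take $y=as_ib$ with $a,b\in A$. Since $\gamma_\epsilon y\to\partial y\oplus\partial y$ and $\<\partial w_\epsilon,\partial y\>=\<w_\epsilon,y\>$, we find
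\[
3\<w_\epsilon,as_ib\>\to\<\delta_i(x),a\otimes b^\circ\>.
\]
By \eqref{eqn:vector}, \eqref{eqn:speed} and asymptotic centrality, it follows that
\begin{equation}\label{eqn:correlation}
\big\langle\epsilon_k^{-1}[x,\Omega_k],T(s_i\Omega_k)\big\rangle\to\tfrac13\<\delta_i(x),T\>
\end{equation}
for all $T\in A\odot A^\circ$, and then for all $T$ in its closure in $M\otimes_{\max}M^\circ$.

Let $X$ be an $n$-tuple of self-adjoint elements of $A$, and let $\zeta\in(A\odot A^\circ)^n$. The vectors $v_k:=(\zeta_j(s_i\Omega_k))_j$ have asymptotically coarse coordinates. The vectors $\epsilon_k^{-1}D_X\Omega_k$ are bounded and lie in the range of $D_X$. So \eqref{eqn:correlation} and Lemma~\ref{lem:resolvent} give
\[
\tfrac13\<\delta_i(X),K_X\zeta\>=\lim_{\lambda\to0}\lim_k\big\langle\epsilon_k^{-1}D_X\Omega_k,(R_\lambda-P_k)v_k\big\rangle=0.
\]
Therefore $K_X\delta_i(X)=0$.
\end{proof}

\begin{thm}\label{thm:characterization}
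Let $\delta$ be a real closable derivation from a weakly dense unital $*$-subalgebra of $M$ to a coarse bimodule. Then $\delta$ is approximately inner if and only if it is rigid on $M(1-z)$.
\end{thm}
\begin{proof}
Suppose $\delta$ is rigid on $M(1-z)$. By Lemma~\ref{lem:deformation}.(1), $\Omega_k$ differs by a null sequence from the sum of the vectors in parts (1) and (2) of Proposition~\ref{prop:key}. Hence each $(s_i\Omega_k)_k$ is asymptotically coarse, and Lemma~\ref{lem:deformation}.(2) applies.

Conversely, suppose $\delta$ is approximately inner. We will find $f\in\A$, close to $1$ on $M(1-z)$, such that $x\mapsto\delta(fxf)$ is bounded. By Lemma~\ref{lem:affiliated}, $\delta_i=[\cdot,\xi_i]$ with $\xi_i\in\Aff(\M)$. Since $\delta_i=\delta_i^\dagger=[\cdot,-J\xi_i]$, we may assume $J\xi_i=-\xi_i$. For $m\in\N$, let $\pi_m$ be the bimodular projection on $L^2(\M)^{\oplus\N}$ that multiplies the $i$th coordinate on the right by $1_{[0,m]}(|\xi_i|)$ if $i\leq m$, and by $0$ otherwise. These projections commute with $J$ and increase to $1$. On $\A$ we have $\pi_m\delta=[\cdot,\xi^m]$, where $\xi^m:=(\xi_i1_{[0,m]}(|\xi_i|))_{i\leq m}\in\M^m$.

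Fix $m$ and $t>0$. Define a normal completely positive map $\Psi$ on $M$ by $\tau(a\Psi(b))=\<a\xi^mb,\xi^m\>$, and put $\kappa:=\Psi(1)$. The map $\Psi$ is bounded on $L^2(M)$, and it is symmetric because $J\xi^m=-\xi^m$. The derivation $\delta':=(1-\pi_m)\delta$ is real, and it is closable as an $L^2$-bounded perturbation of $\delta$. Let $\Delta':=\delta'^*\bar\delta'$. Expanding $\|\delta(x)\|^2=\|\delta'(x)\|^2+\|[x,\xi^m]\|^2$ gives
\[
(\Delta+2\Psi)(x)=\Delta'(x)+\kappa x+x\kappa.
\]
By the Trotter product formula, this operator generates a semigroup of completely positive contractions of $M$. So $\psi:=(1+t(\Delta+2\Psi))^{-1}$ is a normal completely positive contraction. Put $f_m:=\psi(1)$. Then $f_m\in\A$ and $0\leq f_m\leq1$. Pairing the equation $(1+t(\Delta+2\Psi))f_m=1$ with $f_m$ gives $\|\delta'(f_m)\|^2+2\|f_m\xi^m\|^2\leq1/t$. Hence
\begin{equation}\label{eqn:energy}
\|\delta(f_m)\|^2\leq2/t,\qquad\|f_m\xi^l\|=\|\xi^lf_m\|\leq t^{-1/2}\quad(l\leq m).
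\end{equation}

Let $\Theta_t$ be the vector of $\rho_t$, and let $\Theta_t^c$ be its coarse component. The resolvent identity $\rho_t-\psi=2t\rho_t\Psi\psi$ shows that
\[
a\otimes b^\circ\mapsto\tau\big(a(\rho_t-\psi)(b)\big)=2t\<\rho_t(a)\xi^m\psi(b),\xi^m\>
\]
is a normal positive functional on $\M$. Since $\psi$ is completely positive, it is dominated by the vector functional of $\Theta_t$. Being normal on $\M$, it is then dominated by that of $\Theta_t^c$. In particular,
\begin{equation}\label{eqn:mass}
\tau((1-z)(1-f_m))\leq\eta(t)^2,\qquad\text{where }\eta(t):=\|(1-z)\Theta_t^c\|.
\end{equation}
The bound does not depend on $m$, and $\eta(t)\to0$ as $t\to0$ by \eqref{eqn:gap}.

Let $f$ be a weak$^*$ cluster point of $(f_m)$. Then $f\in\A$, $0\leq f\leq1$, and $f$ satisfies \eqref{eqn:mass} as well as \eqref{eqn:energy} for every $l$. For $x\in(A)_1$ we get
\[
\|\delta(fxf)\|=\lim_l\|[fxf,\xi^l]\|\leq2t^{-1/2}.
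\]
Thus $\|(1-\rho_r)(fxf)\|_2\leq2(r/t)^{1/2}$ for $r>0$, and by density this holds for all $x\in(M)_1$. If $x\in(M(1-z))_1$, then also $\|x-fxf\|_2\leq2\eta(t)$, so
\[
\|x-\rho_r(x)\|_2\leq2\eta(t)+2(r/t)^{1/2}.
\]
Letting $r\to0$ and then $t\to0$ proves rigidity on $M(1-z)$.
\end{proof}

In particular, an algebra with no amenable summand is $L^2$-rigid if and only if all its densely defined real closable derivations into coarse bimodules are approximately inner.

\begin{cor}\label{cor:rigid}
Let $A\subset M$ be a weakly dense finitely generated unital $*$-subalgebra. If $M$ is $L^2$-rigid, then $\sigma(A,\tau)=1-\beta_0(M,\tau)$. If $M$ is a $\II_1$ factor and $\sigma(A,\tau)>1$, then $M$ is non-amenable, is not $L^2$-rigid, is prime, and does not have property Gamma.
\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{thm:characterization} and \eqref{eqn:criterion}. For the second, use in addition Theorem~\ref{thm:amenable} and the fact that a non-amenable $\II_1$ factor that is not prime or has property Gamma is $L^2$-rigid \cite[Corollary 4.6]{Pet09}.
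\end{proof}

\begin{cor}\label{cor:heredity}
Let $\delta$ be as in Theorem~\ref{thm:characterization}. If its restriction to some weakly dense unital $*$-subalgebra is approximately inner, then $\delta$ is approximately inner.
\end{cor}
\begin{proof}
Let $\rho_t^0$ be the resolvents of the restriction. The closed quadratic form of $\delta$ extends that of the restriction, so $1-\rho_t\leq1-\rho_t^0$ on $L^2(M)$. Hence rigidity on $M(1-z)$ passes from the restriction to $\delta$.
\end{proof}

\section{Regular Amenable Subalgebras}\label{sec:regular}

Given a regular amenable subalgebra $Q$, Proposition~\ref{prop:key}.(3) handles the singular component of $\Omega_k$ over $Q$. If the coarse component does not vanish, it supplies weak compactness vectors in the sense of Ozawa and Popa \cite{OP10a}, without any approximation property. To these we apply the spectral gap method of \cite{OP10b}. We begin with a variant of the approximate bimodularity estimates of \cite{Pet09,OP10b}.

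For $0<r\leq1$, define
\[
V_r\colon L^2(M)\to L^2\big((0,r);L^2(\M)^{\oplus\N}\big),\qquad(V_ry)(t):=\delta\rho_t(y).
\]
Then $V_r^*V_r=\int_0^r\Delta(1+t\Delta)^{-2}\,dt=1-\rho_r$. For a separable Hilbert space $\K$, we view $L^2(M)\otimes\K$ as a multiple of the \emph{trivial} bimodule, and write $V_r$ for $V_r\otimes1$.

\begin{lem}\label{lem:bimodular}
For each $x\in\A$ there is a constant $C_x$ such that, for all $0<r\leq1$ and all subtracial $y\in L^2(M)\otimes\K$,
\[
\|V_r(xy)-xV_r(y)\|+\|V_r(yx)-V_r(y)x\|\leq C_xr^{1/4}.
\]
\end{lem}
\begin{proof}
In an orthonormal basis of $\K$, the vector $y$ is a row $(y_j)$ over $M$ with $\sum_jy_jy_j^*\leq1$. Apply maps entrywise, and set $y':=\rho_t(y)$ and $w:=\rho_t(xy)-xy'$. These rows have entries in $\A$, and their operator norms are at most $1$ and $2\|x\|$. For $v\in\A$, the resolvent equation gives
\[
\<\rho_t(xy_j),v\>+t\<\delta\rho_t(xy_j),\delta(v)\>=\<y_j,x^*v\>=\<y_j',x^*v\>+t\<\delta(y_j'),\delta(x^*v)\>.
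\]
By the Leibniz rule this becomes
\[
\<w_j,v\>+t\<\delta(w_j),\delta(v)\>=t\<\delta(y_j'),\delta(x^*)v\>-t\<\delta(x)y_j',\delta(v)\>.
\]
Take $v=w_j$, sum over $j$, and use $\|\delta(y')\|\leq\frac12t^{-1/2}$. This yields
\[
\|\delta(w)\|^2\leq t^{-1/2}\|x\|\|\delta(x)\|+\|\delta(x)\|\|\delta(w)\|.
\]
So for $t\leq1$, the vector $\delta\rho_t(xy)-x\delta\rho_t(y)=\delta(w)+\delta(x)y'$ has norm at most $Ct^{-1/4}$, with $C$ depending only on $x$. Squaring and integrating over $(0,r)$ bounds the first term in the statement. The second is bounded by taking adjoints.
\end{proof}

\begin{thm}\label{thm:regular}
Suppose $M$ has a diffuse regular amenable von Neumann subalgebra $Q$. Then every real closable derivation from a weakly dense unital $*$-subalgebra $A\subset M$ to a coarse bimodule is approximately inner. In particular, $\sigma(A,\tau)=1$ if $A$ is finitely generated.
\end{thm}
\begin{proof}
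Adjoining the center of $M$ to $Q$ preserves the hypotheses, so assume $Q$ contains it. Take $\Omega_k$ from Lemma~\ref{lem:deformation}, and let $\Omega_k=\Omega_k^c+\Omega_k^s$ be its decomposition into coarse and singular components over $Q$. Then
\[
\Omega_k=\Omega_kz+\Omega_k^s(1-z)+\theta_k,\qquad\theta_k:=\Omega_k^c(1-z).
\]
By Proposition~\ref{prop:key} and Lemma~\ref{lem:deformation}.(2), it suffices to prove $\|\theta_k\|\to0$. Suppose instead that $\lim_\omega\|\theta_k\|>0$ for a free ultrafilter $\omega$. The $\theta_k$ are subtracial and asymptotically central for $M$, by the last assertion of Proposition~\ref{prop:key}. So $\lim_\omega\<x\theta_k,\theta_k\>=\tau(cx)$ for a non-zero central $c$ with $0\leq c\leq1-z$.

\medskip\noindent\textbf{Step 1: weak compactness vectors.} The vector functional of $\theta_k$ is normal on $Q\bar\otimes Q^\circ$. Let $y_k$ be the square root of its density, regarded as an element of $L^2(M)\otimes\K$ with $\K:=L^2(M^\circ)$. For $x\in M$,
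\[
\|xy_k\|^2=\|y_kx^*\|^2=\<E_Q(x^*x)\theta_k,\theta_k\>.
\]
Hence $y_k$ is subtracial and, since $c\in Q$,
\begin{equation}\label{eqn:marginal}
\lim_\omega\|xy_k\|^2=\tau(cx^*x).
\end{equation}
For $u\in\mathcal U(Q)$ and $g\in\mathcal N_M(Q)$, let $W_u$ and $U_g$ be the unitaries on $\K$ given by left multiplication by $u^\circ$ and conjugation by $g^\circ$. Then
\begin{equation}\label{eqn:weak_compact}
\|uy_k-W_uy_k\|\to0,\qquad\|gy_k-U_g(y_kg)\|\to0.
\end{equation}
Indeed, the first norm equals $\|[u,\theta_k]\|$. The second limit follows from $\|g\theta_kg^*-\theta_k\|\to0$ and the Powers--St{\o}rmer inequality.

\medskip\noindent\textbf{Step 2: $\eta(r):=\lim_{k\to\omega}\|V_ry_k\|$ tends to zero with $r$.} Let $B(L^2(M))$ act on the first leg of $L^2(\M)$ in the target of $V_r$. This action extends the left action of $M$, and commutes with the right action and with operators on $\K$. Put $\zeta_{m,k}:=V_{1/m}y_k$, write $\operatorname{Lim}$ for $\lim_{m\to\omega}\lim_{k\to\omega}$, and define
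\[
\varphi(T):=\operatorname{Lim}\<T\zeta_{m,k},\zeta_{m,k}\>\qquad(T\in B(L^2(M))).
\]
As $\eta$ is monotone, we must show $\varphi(1)=0$. For $x\in\A$ and $g\in\mathcal N_M(Q)$, Lemma~\ref{lem:bimodular} together with \eqref{eqn:marginal} and \eqref{eqn:weak_compact} gives
\[
\varphi(x^*x)\leq\tau(cx^*x),\qquad\operatorname{Lim}\|x\zeta_{m,k}-U_g\zeta_{m,k}x\|\leq2\|x-g\|_2.
\]
Consider the seminorm $N(x):=\sup_{\|T\|\leq1}|\varphi(Tx-xT)|$ on $\A$. The first inequality shows $N(x)\leq2\|x\|_2$, so $N$ extends continuously to $L^2(M)$. Apply the second to $(x,g)$ and to $(x^*,g^*)$, and use $\<TU_g\zeta x,\zeta\>=\<T\zeta,U_{g^*}\zeta x^*\>$. This gives $N(x)\leq4\|x-g\|_2$. Thus the extension of $N$ vanishes on $\mathcal N_M(Q)$, and by regularity it vanishes identically.

So $\varphi$ is $\A$-central, and $\varphi|_\A=\tau(c'\,\cdot\,)$ for a central $c'$ with $0\leq c'\leq c$. By the characterization of amenable traces \cite[Theorem 6.2.7]{BO08},
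\[
\Big|\sum_j\tau(c'a_jb_j)\Big|\leq\Big\|\sum_ja_j\otimes b_j^\circ\Big\|_{\min}\qquad(a_j,b_j\in\A).
\]
Given $a_j,b_j\in M$, apply this to $\rho_t(a_j),\rho_t(b_j)\in\A$ and let $t\to0$. Since $\rho_t\otimes\rho_t^\circ$ is contractive for the minimal norm, the inequality holds on all of $M$. Now (A2) and $c'\leq1-z$ force $c'=0$, as required.

\medskip\noindent\textbf{Step 3: the contradiction.} Let $\Theta_r$ be the vector of $\rho_r$. For a subtracial $y$, viewed as a row over $M$, equation \eqref{eqn:vector} gives $\|[y,\Theta_r]\|=\sqrt2\|V_ry\|$. For $u\in\mathcal U(Q)$ we have
\[
[u,\Theta_r]y_k=[uy_k,\Theta_r]-u[y_k,\Theta_r].
\]
By \eqref{eqn:weak_compact}, the norm of each term on the right tends to $\sqrt2\,\eta(r)$ along $\omega$. By \eqref{eqn:marginal}, the entries of $y_k$ satisfy $\sum_jy_{k,j}y_{k,j}^*\to c$ weak$^*$ along $\omega$. Therefore
\[
\sup_{u\in\mathcal U(Q)}\|[u,\Theta_r]c^{1/2}\|\leq2\sqrt2\,\eta(r).
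\]
Choose $\lambda>0$ with $e:=1_{[\lambda,1]}(c)\neq0$. Then $[ue,\Theta_r]=[u,\Theta_r]e+u[e,\Theta_r]$ tends to zero with $r$, uniformly in $u$. That is, $\delta$ is rigid on $Qe$. By Lemma~\ref{lem:deformation}.(1), the distance from $\Omega_ke$ to the $Q$-central vectors tends to zero. These vectors are singular because $Q$ is diffuse, so $\|\Omega_k^ce\|\to0$. This contradicts $\lim_\omega\|\theta_ke\|^2=\tau(ce)>0$.
\end{proof}

\begin{cor}\label{cor:cartan}
In each of the following cases $M$ has no diffuse regular amenable subalgebra.
\begin{enumerate}
\item $M=A''$ for a finitely generated $A$ with $\sigma(A,\tau)>1$. For instance, $M=W^*(x_1,\ldots,x_n)$ with $n\geq2$ and $\Phi^*(x_1,\ldots,x_n)<\infty$.
\item $M$ is a non-amenable $\II_1$ factor that is not $L^2$-rigid. For instance, $M$ has an unbounded real closable derivation into a coarse bimodule whose domain is weakly dense and contains a non-amenability set.
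\item $M=L(\Gamma)$ for a countable group $\Gamma$ with $\beta_1^{(2)}(\Gamma)>0$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Theorem~\ref{thm:regular}, since finite free Fisher information gives $\sigma=n$ \cite{CN21}. By Theorems~\ref{thm:characterization} and~\ref{thm:regular}, an algebra with such a subalgebra and no amenable summand is $L^2$-rigid. This proves (2), where the example is \cite[Theorem 1.1]{DI16}. In (3), $\Gamma$ is non-amenable and has an unbounded cocycle into $\ell^2(\Gamma)$ \cite{PT11}. Hence $L(\Gamma)$ has no amenable summand and is not $L^2$-rigid \cite{Pet09}.
\end{proof}

\section{Upper and Lower Free Stein Dimensions}\label{sec:upper_lower}

The invariants $\overline\sigma(M,\tau)$ and $\underline\sigma(M,\tau)$ of \cite{CN22} are the limit superior and limit inferior of $\sigma(\C\<X\>,\tau)$ along the finite self-adjoint subsets $X\subset M$, directed by inclusion. We compute them by adjoining a generic element to a suitable generating set. The long words in Step 2 below are taken from Popa and Vaes's proof that the first continuous $L^2$-cohomology vanishes \cite{PV15}.

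We need two theorems of Popa, which are also used there. Every $\II_1$ factor $N$ with separable predual contains an irreducible hyperfinite subfactor $R$ \cite{Pop81}. For such an $R$, the ultrapower $R^\omega$ contains a sequence of $*$-free Haar unitaries that is free from $N$ \cite{Pop95}.

\begin{thm}\label{thm:eventually}
Let $(M,\tau)$ be a finitely generated tracial von Neumann algebra. There is a finite generating set $Y\subset M$ such that
\[
\sigma(A,\tau)=1-\beta_0(M,\tau)
\]
for every finitely generated unital $*$-algebra $A$ with $Y\subset A\subset M$.
\end{thm}
\begin{proof}
Let $\mathcal P$ be the countable set of minimal central projections $p$ for which $Mp$ is a $\II_1$ factor. Choose irreducible hyperfinite subfactors $R_p\subset Mp$. Let $R$ be generated by the $R_p$, the center of $M$, and the matrix summands of $M$. It is a countable direct sum of singly generated amenable algebras, so it is amenable and finitely generated. Take a weakly dense $B=\C\<X_B\>\subset R$, with $X_B$ finite, that contains a self-adjoint generator $c$ of the center of $M$. Let $A_0=\C\<X\>$, with $X\supset X_B$, be the $*$-algebra generated by $B$ and a finite set $F$ of unitaries generating $M$.

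\medskip\noindent\textbf{Step 1: reduction to countably many compact sets.} Let $\delta\in\Der_{1\otimes1}(A_0,\tau)$. The bimodule $L^2(\M)$ is coarse over every von Neumann subalgebra of $M$. So by Theorem~\ref{thm:characterization}, applied to real and imaginary parts, $\delta$ is approximately inner on each unital $*$-subalgebra with amenable weak closure. By Lemma~\ref{lem:affiliated}, the derivation
\[
\delta^\sharp:=\delta-[\cdot,\xi_\delta]\colon A_0\to\Aff(\M),\qquad\xi_\delta:=D_{X_B}^{-1}\delta(X_B),
\]
vanishes on $B$. Applying it to $cx=xc$ gives $(c\otimes1-1\otimes c^\circ)\delta^\sharp(x)=0$. Thus $\delta^\sharp(x)$ is supported under $\sum_pp\otimes p^\circ$, where $p$ runs over all minimal central projections.

If $Mp$ is a matrix algebra, then $(p\otimes p^\circ)\delta^\sharp=0$. To see this, let $x=x^*\in A_0$. As $Bp=Mp$, we can subtract a self-adjoint element of $B$ and assume $xp=0$. Since $W^*(x)$ is amenable, $\delta^\sharp(x)=[x,\xi]$ for some $\xi\in\Aff(\M)$, and this is annihilated by $p\otimes p^\circ$.

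It follows that if $\delta$ is not approximately inner, then
\[
\Lambda_{p,u}(\delta):=(p\otimes p^\circ)\delta^\sharp(u)\neq0\qquad\text{for some }p\in\mathcal P,\ u\in F.
\]
We can write $\Lambda_{p,u}(\delta)=\sum_jg_j\delta(x_j)$ with $g_j\in\Aff(\M)$ independent of $\delta$. With $h:=(1+\sum_jg_jg_j^*)^{-1/2}$, the map $h\Lambda_{p,u}$ is bounded from $\|\cdot\|_X$ to $L^2(\M)$ and has the same kernel as $\Lambda_{p,u}$. For $p\in\mathcal P$, $u\in F$, $C\in\N$, and $\zeta$ in a fixed countable dense subset of $L^2(\M)$, let
\[
\cS:=\big\{\delta\in\Der_{1\otimes1}(A_0,\tau)\colon\|\delta\|_X\leq C,\ \|\delta^*(1\otimes1)\|_2\leq C,\ |\<h\Lambda_{p,u}(\delta),\zeta\>|\geq1\big\}.
\]
These countably many sets are weakly compact. Each $\delta$ that is not approximately inner belongs to one of them, with $C$ as large as we like. Fix a non-empty such set $\cS$.

\medskip\noindent\textbf{Step 2: $\sup_{w\in(A_0)_1}\inf_{\delta\in\cS}\|\delta(w)\|=\infty$.} For $b_1,\ldots,b_m\in(B)_1$ and $w:=b_1ub_2u\cdots b_mu$, we have
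\[
\delta^\sharp(w)=T\delta^\sharp(u),\qquad T:=\sum_{l=1}^m(b_1u\cdots b_{l-1}ub_l)\otimes(b_{l+1}u\cdots b_mu)^\circ.
\]
Take $*$-free Haar unitaries $a_1,a_2,\ldots\in R_p^\omega$ that are free from $Mp$, and represent them by sequences in $(B)_1$. As the $b_l$ run through these sequences, $T(p\otimes p^\circ)$ converges along $\omega$ in $*$-moments, for the normalized trace of the corner, to a sum of $m$ elementary tensors of unitaries. Their first legs $a_1,\ a_1ua_2,\ a_1ua_2ua_3,\ldots$ are $*$-free Haar unitaries, and hence so are the tensors themselves.

By the free central limit theorem, we can therefore choose words $w_m\in(A_0)_1$ so that the corresponding operators $m^{-1/2}T_m(p\otimes p^\circ)$ converge in $*$-moments to a circular element. A circular element has trivial kernel. Thus the projections $q_m:=1_{[m^{1/4},\infty)}(|T_m|)(p\otimes p^\circ)$ converge to $p\otimes p^\circ$ in measure. For every $\delta\in\cS$,
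\[
q_m\Lambda_{p,u}(\delta)=t_m\delta^\sharp(w_m),\qquad t_m:=q_m|T_m|^{-2}T_m^*,\qquad\|t_m\|\leq m^{-1/4}.
\]
Suppose there were $\delta_m\in\cS$ with $\|\delta_m(w_m)\|$ bounded. The set $\{\xi_\delta\colon\delta\in\cS\}$ is bounded in measure, so the sequence $\delta_m^\sharp(w_m)$ would be bounded in measure too. Then $\Lambda_{p,u}(\delta_m)\to0$ in measure. The sequence $h\Lambda_{p,u}(\delta_m)$ is bounded in $L^2(\M)$, so it would tend to zero weakly. This contradicts the definition of $\cS$.

\medskip\noindent\textbf{Step 3: a generic element.} We claim that
\[
G_\cS:=\big\{y\in(M)_1\colon\text{for some $\delta\in\cS$, }|\<y,\delta^*(T)\>|\leq C\|T\|_2\text{ for all }T\in A_0\odot A_0^\circ\big\}
\]
is nowhere dense in the complete metric space $((M)_1,\|\cdot\|_2)$. The identity
\[
\<\delta(x),a\otimes b^\circ\>=\<\delta(a^*xb^*)-\delta(a^*)xb^*-a^*x\delta(b^*),1\otimes1\>
\]
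shows that $\sup_{\delta\in\cS}\|\delta^*(T)\|_2<\infty$ for each $T\in A_0\odot A_0^\circ$. Suppose $y\in A_0$ is a limit of elements $y_k\in G_\cS$ with witnesses $\delta_k$. Any weak cluster point $\delta\in\cS$ of $(\delta_k)$ then satisfies
\[
|\<\delta(y),T\>|\leq\limsup_k|\<y,\delta_k^*(T)\>|=\limsup_k|\<y_k,\delta_k^*(T)\>|\leq C\|T\|_2,
\]
and so $\|\delta(y)\|\leq C$. If the closure of $G_\cS$ had interior, it would contain $y_0+r(A_0)_1$ for some $y_0\in A_0$ with $\|y_0\|<1$ and some $r>0$. For all $w\in(A_0)_1$ we would get
\[
\inf_{\delta\in\cS}\|\delta(w)\|\leq r^{-1}\Big(C+\sup_{\delta\in\cS}\|\delta(y_0)\|\Big),
\]
contrary to Step 2. This proves the claim.

By the Baire category theorem, some $y\in(M)_1$ lies in none of the sets $G_\cS$. Put $Y:=X\cup\{y,y^*\}$. Let $A\supset Y$ and $\delta=\delta^\dagger\in\Der_{1\otimes1}(A,\tau)$. If $\delta|_{A_0}$ were not approximately inner, it would belong to some $\cS$ with $C\geq\|\delta(y)\|$, and it would witness $y\in G_\cS$. So $\delta|_{A_0}$ is approximately inner. By Corollary~\ref{cor:heredity} so is $\delta$, and \eqref{eqn:criterion} finishes the proof.
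\end{proof}

\begin{cor}\label{cor:upper_lower}
Every tracial von Neumann algebra, separable or not, satisfies $\underline\sigma(M,\tau)=1-\beta_0(M,\tau)$. If $M$ is finitely generated, then also $\overline\sigma(M,\tau)=1-\beta_0(M,\tau)$.
\end{cor}
\begin{proof}
The second claim is immediate from Theorem~\ref{thm:eventually}. For the first, the projections $e_X$ decrease to the projection onto the $M$-central vectors, so $\beta_0(W^*(X),\tau)\to\beta_0(M,\tau)$. We always have $\sigma(\C\<X\>,\tau)\geq1-\beta_0(W^*(X),\tau)$. Theorem~\ref{thm:eventually}, applied to the algebras $W^*(X)$, shows that equality holds cofinally.
\end{proof}

According to the recently announced solution of the generator problem \cite{OAI26b}, finite generation is the same as having separable predual. Some such assumption is needed for $\overline\sigma$. For a free group on uncountably many generators, any finite subset of the group factor is free from all but countably many of the generators. Free additivity \cite{CN21} then gives $\overline\sigma=\infty$.

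\begin{ex}
Let $S$ be a free semicircular $n$-tuple with $n\geq2$. Let $Y\subset W^*(S)$ consist of the real and imaginary parts of a set provided by Theorem~\ref{thm:eventually}. Adjoining elements of $W^*(S)$ cannot decrease $\delta_0$ \cite{Voi98b}, and $\delta_0\leq\delta^*$ \cite{BCG03}. Hence
\[
\sigma(\C\<S\cup Y\>,\tau)=1<n\leq\delta^*(S\cup Y),
\]
so the gap in the middle inequality of \eqref{eqn:chain} can be arbitrarily large. $\hfill\blacksquare$
\end{ex}

\begin{rem}
For a finitely generated $\II_1$ factor, Theorem~\ref{thm:eventually} shows that the free Stein dimension is independent of the generators only if it is always $1$. We have proved that this happens when the factor is amenable or $L^2$-rigid, but we have not proved the converse. For any other factor, Theorem~\ref{thm:characterization} gives a closable derivation that is not approximately inner. We do not know whether it can be chosen with a finitely generated weakly dense domain and with $1\otimes1$ in the domain of its adjoint.
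\end{rem}

\end{document}
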